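\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Hd}{\mathbb{H}^d}
\newcommand{\Hb}{\overline{\mathbb{H}}{}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Fh}{\widehat{F}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{From rigid blocks to hyperbolic Dehn filling in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge4$ we construct a geometrically finite hyperbolic $d$-manifold, with Zariski dense holonomy and a single cusp of rank two, all but finitely many of whose Dehn fillings are convex cocompact and infinitesimally rigid. The fillings have infinite volume, and each of their boundary subgroups is flexible. Infinitely many such fillings of a cusp of rank $r\ge2$ can occur exactly when $d\ge 2r-1$. The examples come from a universality theorem, which also produces convex cocompact groups whose deformation spaces have arbitrary singularities. Finally, we prove the conjecture of Kerckhoff and Storm that finite volume manifolds with geodesic boundary are rigid when $d\ge5$.
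\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic $3$-manifolds have two sources of flexibility. A cusp of rank two can be deformed, and by Thurston's theorem \cite{Th} all but finitely many of its Dehn fillings are hyperbolic. A conformal boundary can also be deformed, and by Ahlfors--Bers theory the deformation extends over the manifold. In higher dimensions lattices are infinitesimally rigid, even when they have cusps \cite{We1,GR}, so Dehn filling by deformation of the holonomy can only occur in infinite volume.

Kerckhoff and Storm \cite{KS1} showed that it does occur in dimension $4$. Removing two walls from the ideal $24$-cell, they obtained a reflection group $\Gamma_{22}$ with a smooth curve of deformations. This curve contains infinitely many discrete quotients of $\Gamma_{22}$ that are geometrically finite and infinitesimally rigid, although they have infinite covolume, non-geodesic convex core boundary, and flexible boundary subgroups. These quotients all have cusps, and they have torsion of unbounded order.

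Martelli and Riolo \cite{MR} used the same polytopes to deform finite volume cone $4$-manifolds, and Riolo and Seppi \cite{RS} studied the character varieties of $\Gamma_{22}$ further. Choi, Lee and Marquis \cite{CLM} found fillings in several dimensions above $3$, but their structures are convex projective. McMullen \cite{Mc} and Weisman \cite{Ws} proved that a deformation of a geometrically finite group is a Dehn filling once it behaves like one on the cusps. Their theorems do not supply the deformations or address rigidity.

Our main result extends the theorem of \cite{KS1} to all dimensions, to manifolds, and to all but finitely many slopes. Throughout, $d\ge4$ and $G$ is the group of orientation preserving isometries of $\Hd$. A \emph{boundary subgroup} of a discrete group is the stabilizer of a component of its domain of discontinuity.

\begin{thm}\label{main}
For every $d\ge 4$ there is a torsion-free, Zariski dense, geometrically finite group $\Gamma<G$ with a single cusp, whose group is $P\cong\Z^2$, such that near the inclusion $\Hom(\Gamma,G)$ is the product of the conjugation orbit and a smooth $2$-disc. For all but finitely many $m\in P$ there is a representation $\rho_m$ in this disc, tending to the inclusion as $m\to\infty$, whose image $\Lambda_m$ has the following properties.
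\begin{enumerate}
\item The kernel of $\rho_m$ is the normal closure of $m$. The group $\Lambda_m$ is discrete and convex cocompact, and it is torsion-free when $m$ is primitive.
\item The inclusion of $\Lambda_m$ in $G$ is infinitesimally rigid.
\item $\Lambda_m$ is Zariski dense and has infinite covolume. The boundary of its convex core is not totally geodesic.
\item Every boundary subgroup of $\Lambda_m$ is convex cocompact and admits nontrivial deformations through discrete, faithful, convex cocompact representations.
\item A cocompact lattice of $G$, independent of $m$, surjects onto $\Lambda_m$.
\end{enumerate}
\end{thm}

The range of dimensions is optimal, since (2) and (3) are incompatible for convex cocompact $3$-manifolds. We also determine exactly which cusps of higher rank can be closed.

\begin{thm}\label{rank}
Let $r\ge2$. If $r\le (d+1)/2$, there is a torsion-free geometrically finite group $\Gamma<G$ with a single cusp, of group $P\cong\Z^r$, and there are representations $\rho_n$ converging to the inclusion whose images are torsion-free, convex cocompact, and satisfy (2)--(5) above. The kernel of $\rho_n$ is the normal closure of a rank $r-1$ subgroup of $P$.

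If $r>(d+1)/2$ and $\Gamma<G$ is any discrete group with a parabolic subgroup of rank $r$, then every representation near the inclusion has a parabolic element in its image.
\end{thm}

The same numerical bound governs geometric limits of cyclic groups, by work of Maloni and Pozzetti \cite{MP}. What is new here is that every allowed rank is attained by rigid, Zariski dense fillings.

Both theorems rest on the fact that a deformation space can be prescribed in advance. Say that a subgroup of $G$ is of \emph{Schottky type} if it is torsion-free, geometrically finite, and is the free product of a free group with representatives of its conjugacy classes of maximal parabolic subgroups. Schottky groups and discrete groups of translations are examples.

\begin{thm}\label{universal}
Let $K_0<G$ be of Schottky type. Let $Y\subset\Hom(K_0,G)$ be a closed subscheme containing the inclusion, defined by polynomials with real algebraic coefficients. Then $K_0$ lies in a torsion-free, Zariski dense, geometrically finite group $\Gamma<G$, whose maximal parabolic subgroups are the conjugates of those of $K_0$, with the following property. Each $y\in Y$ near the inclusion extends to a representation $\rho_y$ of $\Gamma$, and
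$$G\times Y\longrightarrow\Hom(\Gamma,G),\qquad (g,y)\longmapsto g\rho_yg^{-1},$$
is an isomorphism of analytic germs at the identity and the inclusions.
\end{thm}

\begin{cor}\label{murphy}
The germ at a real point of any affine scheme of finite type over $\mathbb{Q}$ is the germ of the deformation space of a convex cocompact hyperbolic $d$-manifold.
\end{cor}

For example, the scheme $x^2=0$ gives a manifold that is locally rigid but not infinitesimally rigid. Kapovich and Millson \cite{KM1,KM2} proved universality theorems of this kind for representations that are not required to be discrete or faithful.

Our groups are less explicit than those of \cite{KS1}, and they are not reflection groups. Another difference is that the convex core of $\Gamma_{22}$ has totally geodesic boundary. Kerckhoff and Storm \cite{KS2} proved that compact manifolds with geodesic boundary are infinitesimally rigid for $d\ge4$, and conjectured that rigidity persists in finite volume for $d\ge5$. Yukita \cite{Yu} verified examples in dimension $5$. We prove the conjecture, so this feature of $\Gamma_{22}$ cannot be kept in higher dimensions.

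\begin{thm}\label{fuchsian}
If $d\ge5$, the holonomy of a complete finite volume hyperbolic $d$-manifold with totally geodesic boundary is infinitesimally rigid.
\end{thm}

We do not know whether, for $d=4$, the convex core of the group $\Gamma$ in Theorem \ref{main} can have geodesic boundary.

Here is a guide to the proofs. Section \ref{prelim} contains background and a combination lemma. Section \ref{blocks} introduces the rigid groups that we call blocks. In Section \ref{rigidify} we string blocks along a graph in the conformal boundary of a free group, which makes that group rigid. Section \ref{linkages} encodes polynomial equations by systems of hinges, and Section \ref{deformation} combines the two constructions to prove Theorem \ref{universal} and Corollary \ref{murphy}. Theorems \ref{main} and \ref{rank} are proved in Section \ref{filling}, except for parts (3) and (4), which occupy Section \ref{ends}. Section \ref{fuchsian section} proves Theorem \ref{fuchsian} and can be read independently.

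Several of the techniques are borrowed. The combination lemma is a form of the Klein--Maskit theorem \cite{Ma}, and its use together with separability follows Gitik \cite{Gi} and Baker and Cooper \cite{BC}. Encoding arithmetic by incidence conditions goes back to von Staudt, and underlies \cite{Mn,KM1}.

\section{Preliminaries}\label{prelim}

\subsection{Kleinian groups}\label{kleinian}
Let $k=\mathbb{Q}(\sqrt2)$. We give $\R^{d+1}$, with basis $e_0,\dots,e_d$, the form
$$(x,y)=-\sqrt2\,x_0y_0+x_1y_1+\dots+x_dy_d,$$
and identify $G$ with the identity component of its orthogonal group. The Lie algebra of $G$ is $\g$. The word \emph{rational} will mean defined over $k$. Rational points are dense in $G$, and in the pointwise stabilizer of any rational subspace, by the Cayley transform. The Galois conjugate form is definite, so no rational vector is light-like and no element of $G(k)$ is parabolic.

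Let $S$ be the sphere at infinity and $\Hb=\Hd\cup S$. A discrete group $Q<G$ has limit set $L(Q)$, and we put $\Omega(Q)=S\setminus L(Q)$ and $X(Q)=\Hb\setminus L(Q)$. The action on $X(Q)$ is properly discontinuous. The group is convex cocompact if $X(Q)/Q$ is compact. It is geometrically finite if $X(Q)/Q$ is the union of a compact set and finitely many standard cusp regions, or equivalently if the thick part of the convex core is compact \cite{Bo1}.

A group of Schottky type has totally disconnected limit set, so its domain of discontinuity is connected. A finitely generated subgroup without parabolics acts freely on the tree of the free product. It is therefore free and undistorted, and hence convex cocompact \cite{Hr}.

If $Q$ is nonelementary, its centralizer fixes pointwise the subspace of $\R^{d+1}$ spanned by $L(Q)$. Indeed, a centralizing element scales the attracting null lines of $Q$ by positive factors satisfying $\lambda_i\lambda_j=1$ for $i\ne j$, and there are at least three such lines. In particular, the centralizer in $G$ is trivial when this span has codimension at most $1$. When the span is everything, $Q$ is Zariski dense.

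\subsection{Deformations}\label{deformations}
We regard $\Hom(Q,G)$ as a real scheme. Its Zariski tangent space is the space of cocycles $Z^1(Q;\g)$, and infinitesimal rigidity means $H^1(Q;\g)=0$. If also $H^0(Q;\g)=0$, conjugation identifies the germ of $G$ at the identity with the germ of $\Hom(Q,G)$ at the inclusion \cite{We2}. Small deformations of a convex cocompact group are discrete, faithful and convex cocompact.

We use bending \cite{JM} in the following form. Suppose $B<G$ acts on a tree without inversions, and a nontrivial one-parameter subgroup $z_t$ centralizes the stabilizer of an edge $vw$. Then there is a path of representations of $B$ that restrict to the inclusion on the stabilizer $B_v$ and to conjugation by $z_t$ on $B_w$. If $B_v$ and $B_w$ have trivial centralizers, these representations are not conjugate to the inclusion for small $t\ne0$.

A sequence of representations converges \emph{strongly} if it converges algebraically and the images converge, in the Chabauty topology, to the image of the limit. The next statement is contained in \cite[Thms.~1.3, 1.9, 1.10 and Cor.~1.5]{Ws}; see also \cite{Mc}.

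\begin{thm}\label{strong}
Let $K<G$ be geometrically finite, with every maximal parabolic subgroup conjugate to $P$. Let $\sigma_n\in\Hom(K,G)$ converge to the inclusion. Suppose the restrictions $\sigma_n|_P$ converge strongly and have convex cocompact images, and let $N_n$ be their kernels. Then $\sigma_n$ converges strongly, and $L(\sigma_n(K))\to L(K)$ in the Hausdorff metric. For large $n$ the group $\sigma_n(K)$ is convex cocompact, and the induced representation of $K/\langle\!\langle N_n\rangle\!\rangle$ has finite kernel.
\end{thm}

\subsection{A combination lemma}
Let $A<Q$ be discrete groups. We call an $A$-invariant set $W$ \emph{$(Q,A)$-embedded} if $W\subset X(Q)$ and $qW\cap W=\emptyset$ for all $q\in Q\setminus A$.

\begin{lem}\label{combination}
Let $Q$ be geometrically finite, and let $R$ and $A<Q\cap R$ be convex cocompact. Let $W$ be a nonempty, proper, closed $A$-invariant subset of $X(A)$, and let $V$ be the closure in $X(A)$ of its complement. Suppose $W$ is $(Q,A)$-embedded and $V$ is $(R,A)$-embedded. Put $\Gamma=\langle Q,R\rangle$ and
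$$T_Q=X(Q)\setminus Q(W\setminus V),\qquad T_R=X(R)\setminus R(V\setminus W).$$
\begin{enumerate}
\item[(a)] $\Gamma=Q*_AR$ is discrete and geometrically finite. Its maximal parabolic subgroups are the conjugates of those of $Q$.
\item[(b)] $T_Q$ is $(\Gamma,Q)$-embedded and $T_R$ is $(\Gamma,R)$-embedded. In particular, any $(Q,A')$-embedded set disjoint from $QW$ is $(\Gamma,A')$-embedded.
\item[(c)] If $Q$ is convex cocompact then so is $\Gamma$, and $X(\Gamma)=\Gamma T_Q\cup\Gamma T_R$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $T_Q\subset V$ and $T_R\subset W$, and $T_Q\cap T_R$ is the nonempty set $\Sigma=V\cap W$. Attach to the vertices $\gamma Q$ and $\gamma R$ of the Bass--Serre tree of $Q*_AR$ the \emph{tiles} $\gamma T_Q$ and $\gamma T_R$. By hypothesis $qW\subset V\setminus W$ for $q\in Q\setminus A$, and $rV\subset W\setminus V$ for $r\in R\setminus A$. By induction on distance, every tile other than $T_Q$ on the $Q$ side of the base edge lies in $V\setminus W$, and every tile other than $T_R$ on the $R$ side lies in $W\setminus V$. Thus tiles of distinct nonadjacent vertices are disjoint.

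Since $V/A$ and $W/A$ are compact, the $Q$-translates of $W$ are locally finite in $X(Q)$, and the $R$-translates of $V$ are locally finite in $X(R)$. Hence a point of $\Sigma$ is interior to $T_Q\cup T_R$, and a point of a tile that lies on no translate of $\Sigma$ is interior to that tile. So the union $T$ of the tiles is open in $\Hb$, and each of its points has a neighborhood meeting at most two tiles. It follows that $Q*_AR$ embeds in $G$ as a discrete group and that $T\subset X(\Gamma)$. This proves (b).

By compactness of $\Sigma/A$, there is $\varepsilon>0$ such that the hyperbolic $2\varepsilon$-ball about any point of $\Sigma\cap\Hd$ lies in $T$. Then $T\cap\Hd$ contains its own $\varepsilon$-neighborhood, so $\Hd\subset T$. If $Q$ is convex cocompact, $T/\Gamma$ is a compact open subset of the connected space $X(\Gamma)/\Gamma$, which proves (c).

In general $T/\Gamma$ is the union of a compact set and standard cusp regions of $Q$, which we choose inside $T_Q/Q$. Outside these regions the convex core of $\Gamma$ is compact. Put the fixed point of one of them at infinity. The region is then the complement of a Euclidean neighborhood of an affine subspace on which the cusp group acts cocompactly. The limit set of $\Gamma$ misses the region, so the convex hull lies in the vertical cylinder over that neighborhood. Hence the thick part of the core is compact and there are no further cusps, which completes (a).
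\end{proof}

\section{The blocks}\label{blocks}

By an \emph{arithmetic group} we mean a subgroup of $G(k)$ commensurable with $G(\Z[\sqrt2])$. These are cocompact lattices, and conjugation by $G(k)$ preserves the class. Bergeron, Haglund and Wise \cite{BHW} proved that they virtually retract onto their convex cocompact subgroups. In particular, these subgroups are separable, that is, intersections of subgroups of finite index.

Let $D\subset S$ be a closed round ball whose boundary bounds a rational hyperplane $H$. Choose a second rational hyperplane crossing $H$. By separability there is a torsion-free arithmetic group $\Delta$ such that both hyperplanes project to embedded two-sided hypersurfaces of $\Hd/\Delta$. Let $C$ be the closure of the component of $\Hd\setminus\Delta H$ adjacent to $H$ on the side of $D$. A \emph{block in $D$} is a finite index subgroup $R$ of the stabilizer of $C$ in $\Delta$. The hyperplanes bounding $C$ are its \emph{walls}.

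The quotient $C/R$ is a compact manifold with totally geodesic boundary. Thus $R$ is convex cocompact and Zariski dense, and $\partial D\subset L(R)\subset D$. The components of $\Omega(R)$ are the open round balls beyond the walls. They have disjoint closures, so $L(R)$ is connected.

\begin{lem}\label{block lemma}
Let $R$ be a block in $D$.
\begin{enumerate}
\item[(a)] $H^0(R;\g)=H^1(R;\g)=0$.
\item[(b)] The stabilizer in $R$ of any wall has nontrivial deformations in $G$.
\item[(c)] Let $R'$ be a block in $D'$, where $\partial D$ and $\partial D'$ cross. Then $R\cap R'$ is convex cocompact with limit set $L(R)\cap L(R')$, and its finite index subgroups have trivial centralizer.
\end{enumerate}
\end{lem}

\begin{proof}
The vanishing of $H^1$ is the main theorem of \cite{KS2}, and that of $H^0$ follows from Zariski density. Every boundary component of $C/R$ contains an embedded two-sided totally geodesic hypersurface, coming from the second hyperplane. Bending along it gives (b), by \cite{JM}.

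The first assertion of (c) holds for convex cocompact subgroups of a common discrete group \cite{SS}, and $R$, $R'$ lie in commensurable lattices. Let $C'$ be the convex hull of $L(R')$. The set $H\cap C'$ has nonempty interior in $H$ and is bounded by disjoint hyperplanes of $H$. Its ideal boundary therefore spans the same linear subspace as $H$. This ideal boundary lies in $L(R)\cap L(R')$, so Section \ref{kleinian} gives the last assertion.
\end{proof}

\section{Making a free group rigid}\label{rigidify}

Let $F<G(k)$ be a nontrivial free convex cocompact group. Suppose we are given a rose, embedded in $\Omega(F)/F$ with smooth petals, that represents a free basis of $F$. Let $W\ne X(F)$ be a closed $F$-invariant neighborhood of its preimage in $X(F)$, and let $V$ be the closure of the complement of $W$.

\begin{prop}\label{body}
There is a torsion-free convex cocompact group $\Fh>F$ such that:
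\begin{enumerate}
\item[(a)] $V$ is $(\Fh,F)$-embedded.
\item[(b)] $\Fh$ is the fundamental group of a graph of groups over a subdivision of the rose. The vertex groups are blocks, the edge groups are convex cocompact, and the stable letters are the given basis of $F$. The stabilizers of two distinct vertices of the Bass--Serre tree have intersecting limit sets if and only if the vertices are adjacent.
\item[(c)] $H^0(\Fh;\g)=H^1(\Fh;\g)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Place a small round ball at the vertex of the rose, and follow each petal by a chain of much smaller round balls. We arrange that consecutive balls have crossing boundary spheres and that all other pairs are disjoint. The preimage of this configuration is an $F$-invariant family of closed balls $D_v\subset W\setminus V$, indexed by the vertices of a tree $\mathcal{T}$ on which $F$ acts freely. Two of them meet only if their vertices are adjacent. These conditions are open and $F<G(k)$, so we may take every $D_v$ rational. Choose equivariantly a block $R_v$ in $D_v$, and write $L_v=L(R_v)$.

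\emph{Step 1: the edge groups.} For each edge $e=vw$ choose, equivariantly, a compact neighborhood $U_e\subset W\setminus V$ of $D_v\cap D_w$ in $\Hb$. We take the $U_e$ pairwise disjoint, with $U_e\cap D_u=\emptyset$ for $u\notin e$. By Lemma \ref{block lemma}(c), the closure of $\Hb\setminus U_e$ is a compact subset of $X(R_v\cap R_w)$. By residual finiteness it is $(E_e,1)$-embedded for some finite index subgroup $E_e<R_v\cap R_w$, which we also choose equivariantly. In particular, every nontrivial element of $E_e$ maps the complement of $U_e$ into $U_e$.

Apply Lemma \ref{combination} with $A=1$, once for each $F$-orbit of edges. Part (b) of the lemma preserves the hypotheses at each stage. We obtain a convex cocompact group
$$Q=N\rtimes F,\qquad\text{where $N$ is the free product of all the $E_e$.}$$
In the same way, the free product $A_v<R_v$ of the groups $E_e$ with $v\in e$ is convex cocompact.

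\emph{Step 2: the remaining parts of the limit sets are embedded.} Put $L_v^*=L_v\setminus L(A_v)$, so that $L_v^*/A_v$ is compact. We claim that, as $v$ runs over representatives of the $F$-orbits, the sets $L_v^*/A_v$ embed disjointly in $X(Q)/Q$ and miss the image of $V$.

The set $J_v=V\cup L(F)\cup\bigcup_{e\not\ni v}U_e$ is compact and disjoint from $D_v$. A reduced word in $N$ whose first letter lies in $E_e$ maps $V$ into $U_e$. Hence $QV=NV\subset A_vJ_v$. The closure of $A_vJ_v$ is $A_vJ_v\cup L(A_v)$, and it contains $L(Q)$. Since $L_v$ is $A_v$-invariant and misses $J_v$, the set $L_v^*$ misses both $L(Q)$ and $QV$.

It remains to show that if $x\in L_v^*$, $\gamma\in N$ and $\gamma x\in L_w$, then $v=w$ and $\gamma\in A_v$. Write $\gamma=a\gamma'a'$ with $a\in A_w$, $a'\in A_v$, and $\gamma'$ of minimal length. Suppose $\gamma'\ne1$. Its last letter lies in some $E_e$ with $v\notin e$, and its first letter lies in some $E_{e'}$ with $w\notin e'$. As $a'x\notin U_e$, the point $\gamma'a'x$ lies in $U_{e'}$. But it also lies in $L_w$, a contradiction. So $\gamma'=1$ and $a'x\in L_v^*\cap L_w$. If $v\ne w$, then $L_v\cap L_w$ is empty or equals $L(E_{vw})\subset L(A_v)$. Hence $v=w$, and the claim follows.

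\emph{Step 3: the vertex groups.} By Step 2 and compactness, there are closed $A_v$-invariant neighborhoods $W_v$ of $L_v^*$ in $X(A_v)$ whose quotients still embed disjointly in $X(Q)/Q$ and miss the image of $V$. We also require that $W_v$ miss the $1$-neighborhood of the convex hull of $L(A_v)$. Let $V_v$ be the closure of the complement of $W_v$ in $X(A_v)$.

Then $V_v\subset X(R_v)$ and $V_v/A_v$ is compact. So the elements $r\in R_v$ with $rV_v\cap V_v\ne\emptyset$ form finitely many double cosets of $A_v$. By separability, some finite index subgroup of $R_v$ contains $A_v$ and misses the other double cosets. Replace $R_v$ by this subgroup, equivariantly. It is still a block with limit set $L_v$, and now $V_v$ is $(R_v,A_v)$-embedded.

Applying Lemma \ref{combination} once for each orbit of vertices, we amalgamate $Q$ with the $R_v$ along the $A_v$. Call the result $\Fh$. It is convex cocompact and satisfies (a), and its presentation is that of the graph of groups in (b).

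Since $V_v$ contains a neighborhood of the convex hull of $L(A_v)$ of radius $1$, no element of $R_v\setminus A_v$ takes a point of $L(A_v)$ into $L(A_v)$. So $A_v$ is malnormal in $R_v$. The $E_e$ are the factors of a free product decomposition of $A_v$, so distinct edges at a vertex of the Bass--Serre tree have stabilizers that intersect trivially. Stabilizers of distinct nonadjacent vertices therefore intersect trivially, and have disjoint limit sets by \cite{SS}. This proves (b).

\emph{Step 4: rigidity.} Let $c\in Z^1(\Fh;\g)$. By Lemma \ref{block lemma}(a), the restriction of $c$ to $R_v$ is the coboundary of a unique $\xi_v\in\g$. For an edge $e=vw$ of $\mathcal{T}$ the difference $\xi_v-\xi_w$ is fixed by $E_e$, so it vanishes by Lemma \ref{block lemma}(c). After subtracting a coboundary, $c$ therefore vanishes on $R_v$ for all $v\in\mathcal{T}$. For $f\in F$ and $r\in R_v$ we then have
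$$0=c(frf^{-1})=\bigl(1-\operatorname{Ad}(frf^{-1})\bigr)c(f).$$
Thus $c(f)$ is fixed by $R_{fv}$ and is zero. Hence $c=0$, which proves (c).
\end{proof}

\section{Linkages}\label{linkages}

A \emph{rational circle} is the group $Z<G$ of rotations of a rational positive definite plane $\Pi$, acting trivially on $\Pi^\perp$. A \emph{hinge} is a coset $cZ$ with $c\in G(k)$. Left and right translates of a hinge by $G(k)$ are hinges. A \emph{linkage} in the unknowns $x_1,\dots,x_n\in G$ is a finite list of conditions of the form $x_i^{-1}x_j\in cZ$, where $0\le i,j\le n$ and $x_0=1$. Its solutions form a scheme.

\begin{prop}\label{linkage}
Let $Y\subset G^s$ be a closed subscheme defined by polynomials with real algebraic coefficients, and let $y\in Y$. There is a linkage in $n\ge s$ unknowns, and a solution extending $y$, at which projection to the first $s$ coordinates is an isomorphism of germs onto $(Y,y)$.
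\end{prop}

\begin{proof}
We say that a condition \emph{can be imposed} if, near any given solution, its scheme of solutions is the isomorphic image of that of a linkage with additional unknowns. Conditions that can be imposed separately can be imposed together.

\emph{Step 1: orthogonality.} For a rational vector $u\ne0$, we claim that the condition $(x_iu,x_je_1)=0$ can be imposed. It says that $x_i^{-1}x_j$ lies in the smooth hypersurface $\mathcal{S}=\{g\in G:(u,ge_1)=0\}$.

The space $u^\perp$ has dimension at least $4$ and represents $1$ at both real places of $k$. By the Hasse--Minkowski theorem it contains a rational vector of norm $1$. By Witt's theorem, and after composing with reflections in $e_0$ and $e_2$ if necessary, this vector is $ce_1$ with $c\in G(k)$. The stabilizer $G_u$ is transitive on the vectors of norm $1$ in $u^\perp$. So $\mathcal{S}=G_u\,c\,G_{e_1}$, and rational points are dense in $\mathcal{S}$.

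The Lie algebras of $G_u$ and $G_{e_1}$ are spanned by those of rational circles. Given $g\in\mathcal{S}$, we can therefore choose rational circles $Z_1,\dots,Z_p<G_u$ and $Z_{p+1},\dots,Z_l<G_{e_1}$, with $l=\dim\mathcal{S}$, such that
$$\Phi_h:Z_1\times\dots\times Z_l\to\mathcal{S},\qquad \Phi_h(z)=z_1\cdots z_p\,h\,z_{p+1}\cdots z_l,$$
is a local diffeomorphism at the identity when $h=g$. By the implicit function theorem, for rational $h\in\mathcal{S}$ close to $g$ we have $g=\Phi_h(z)$ at a point $z$ where $\Phi_h$ is a local diffeomorphism. So near $g$ the elements of $\mathcal{S}$ factor, in a locally unique way, through a product of $l$ hinges. Taking the successive partial products between $x_i$ and $x_j$ as new unknowns proves the claim.

The same argument applies to the map $z\mapsto z_1\cdots z_d\,he_1$. It lets us introduce an unknown $x$, confined to a product of $d$ hinges, for which the line $\R xe_1$ is a local coordinate ranging over a neighborhood of any given space-like line. Call this a \emph{variable line}. We can require a variable line to be orthogonal to another one, to a rational vector, or to a vector $x_iu$ with $u$ rational.

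\emph{Step 2: arithmetic.} For $2\le i\le d$ and a vector or line $v$ with $v_1\ne0$, put $[v]_i=v_i/v_1$. Let each of $v,v'$ be a variable line or a vector $x_ju$. Introduce a variable line orthogonal to all basis vectors except $e_1$ and $e_i$, spanned by $e_i-te_1$. It is orthogonal to $v$ exactly when $t=[v]_i$. So the condition $[v]_i=[v']_i$ can be imposed.

A \emph{register} $(a_2,\dots,a_d)$ is a variable line orthogonal to $e_0$, spanned by $e_1+\sum a_ie_i$. Rational affine equations among the entries of one register are orthogonality conditions. Any entry of a register can be equated with any entry of another, or with $[x_ju]_i$, by way of an auxiliary register whose entries are all equal. Addition is performed by the register $(a,b,a+b,0,\dots,0)$. For multiplication, note that the registers $(a,c,0,\dots,0)$ and $(b,-1,0,\dots,0)$ are orthogonal exactly when $c=1+ab$.

In each of these operations the auxiliary quantities are polynomials in the given ones. So we can introduce numerical unknowns and impose any polynomial equations over $k$ on them. Real algebraic coefficients are also allowed, since each is a simple root of its minimal polynomial.

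\emph{Step 3: reading the unknowns.} Consider the functions $f(x)=[xu]_i$, with $u$ rational, that are defined at a given $g\in G$. Their differentials span the cotangent space at $g$. To see this, suppose they all vanish on $\xi g$, where $\xi\in\g$, and let $\pi$ be the projection to $e_0^\perp$. Then $\pi\xi v\wedge\pi v=0$ for a dense set of vectors $v$, and so for all $v$. For $v\in e_0^\perp$ we also have $(\xi v,v)=0$, so $\pi\xi v=0$. Taking $e_0+v$ in place of $v$ gives $\pi\xi e_0=0$. So $\xi$ has rank at most $1$, and being skew it is zero.

Now introduce matrices $M_1,\dots,M_s$ of numerical unknowns near $y$, and impose on them the equations of $Y$, including those of $G^s$. For each $j$ impose $f(x_j)=f(M_j)$ for finitely many functions $f$ as above whose differentials span at $y_j$. Near $y$ these equations are equivalent to $x_j=M_j$, which proves the proposition.
\end{proof}

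\section{Defining the deformation}\label{deformation}

We now prove Theorem \ref{universal}. The plan is to turn a linkage into the requirement that a certain free subgroup stay fixed, and then to enforce this requirement with Proposition \ref{body}.

Let $Q$ be of Schottky type. A small closed half-ball about a point of $\Omega(Q)$ is $(Q,1)$-embedded. Take a high power of a loxodromic element with both fixed points inside this half-ball. For all $g$ near this power, Lemma \ref{combination} shows that $Q*\langle g\rangle$ is again of Schottky type, with the same cusps. We say that we \emph{adjoin} $g$.

Let $y_1,\dots,y_s$ generate $K_0$, so that $Y\subset G^s$. Proposition \ref{linkage} gives a linkage and a solution $(y_1,\dots,y_n)$; put $y_0=1$. For $i>s$, replacing $x_i$ by $x_ic_i$ with $c_i\in G(k)$ gives an equivalent linkage. Since $y_iG(k)$ is dense in $G$, we may assume that $y_{s+1},\dots,y_n$ can be adjoined in turn to $K_0$, and we adjoin them.

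Next consider a condition $x_i^{-1}x_j\in cZ$ of the linkage, where $Z$ rotates the plane $\Pi$. The sphere at infinity of $\Pi^\perp$ has dimension $d-3\ge1$, so a totally disconnected limit set is nowhere dense in it. We can therefore adjoin finitely many rational loxodromic elements $b$ that act trivially on $\Pi$ and whose fixed points span $\Pi^\perp$. By Section \ref{kleinian} their common centralizer is $Z$. This also holds for germs of schemes, because group schemes in characteristic zero are smooth. For each such $b$ put
$$b^*=(y_i^{-1}y_j)\,b\,(y_i^{-1}y_j)^{-1}=cbc^{-1}\in G(k).$$
A representation that fixes $b$ and sends $y_i,y_j$ to $x_i,x_j$ fixes $b^*$ if and only if $c^{-1}x_i^{-1}x_j$ commutes with $b$. So fixing all these $b$ and $b^*$ imposes exactly the condition $x_i^{-1}x_j\in cZ$.

Do this for every condition of the linkage. Then adjoin further rational elements whose fixed points span $\R^{d+1}$. Let $K_1$ be the resulting group. Let $F_1<K_1$ be generated by these further elements together with all the $b$ and $b^*$; it is Zariski dense. For use in Section \ref{ends} we adjoin one last rational element $f_0$, and set
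$$K=K_1*\langle f_0\rangle,\qquad F=F_1*\langle f_0\rangle.$$
Let $\Hom_F(K,G)$ be the scheme of representations of $K$ that restrict to the inclusion on $F$. Since $K$ is the free product of $K_0$ and the free group on the adjoined elements, the germ of $\Hom_F(K,G)$ at the inclusion is the germ of the linkage. Thus restriction to $K_0$ identifies it with the germ of $Y$. Write $\sigma_y$ for the representation of $K$ corresponding to $y\in Y$.

The group $F$ is rational, so it has no parabolics, and it is therefore free and convex cocompact. Choose a free basis consisting of $f_0$ and a basis of $F_1$. Since $\Omega(K)$ is connected of dimension at least $3$, this basis is represented by an embedded rose in $\Omega(K)/K$. Take a regular neighborhood of the rose in $X(K)/K$, and let $W$ be the component of its preimage stabilized by $F$. Then $W$ is $(K,F)$-embedded. Let $V$ be the closure of $X(F)\setminus W$. The preimage of the rose has codimension at least $2$ in $\Omega(F)$, so $V\cap S$ is connected.

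Let $\Fh$ be given by Proposition \ref{body}. By Lemma \ref{combination},
$$\Gamma=K*_F\Fh$$
is geometrically finite with the same cusps as $K_0$. It is torsion-free, and it is Zariski dense because $F$ is. A representation of $\Gamma$ is a pair of representations of $K$ and $\Fh$ that agree on $F$. By Proposition \ref{body}(c), conjugation identifies the germ of $\Hom(\Fh,G)$ with that of $G$. So the germ of $\Hom(\Gamma,G)$ is that of $G\times\Hom_F(K,G)$. Theorem \ref{universal} follows, with $\rho_y$ equal to $\sigma_y$ on $K$ and to the inclusion on $\Fh$. \qed

\begin{proof}[Proof of Corollary \ref{murphy}]
Embed the scheme in affine $s$-space. Embed that in $G^s$ by $(p_j)\mapsto(\nu(p_j)c_j)$, where $\nu$ is a unipotent one-parameter subgroup with algebraic coefficients. Choose the $c_j\in G(k)$ so that the given point goes to a free basis of a Schottky group $K_0$, and apply Theorem \ref{universal}.
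\end{proof}

\section{Filling the cusp}\label{filling}

\subsection{Deforming the cusp group}\label{cusp}
Let $2\le r\le(d+1)/2$, and identify $S\setminus\{\infty\}$ with $\C^{r-1}\oplus\R^{d+1-2r}$ using algebraic coordinates. Let $\epsilon_1,\dots,\epsilon_{r-1}$ be the standard basis of $\C^{r-1}$, and let $\mathbf{1}$ be its sum. Let $P$ be generated by the translations $a_0,a_1,\dots,a_{r-1}$ through $\mathbf{1},i\epsilon_1,\dots,i\epsilon_{r-1}$.

For $t\in\C$ and $w\in\C^{r-1}$ such that the numbers $|1+tw_j|$ are equal and nonzero, define a similarity
$$\tau_t(w):(z,h)\longmapsto\Bigl(\bigl((1+tw_j)z_j+w_j\bigr)_j,\ |1+tw_1|\,h\Bigr).$$
For fixed $t$ these similarities commute. We consider representations of $P$ near the inclusion of the form $y(a_l)=\tau_t(w^l)$, with $w^0=\mathbf{1}$.
\begin{itemize}
\item If $r=2$, let $Y$ consist of those with $t\in\C$ and $w^1=i$. This is a smooth $2$-disc of the affine deformations familiar from \cite{Th}.
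\item If $r\ge3$, let $Y$ consist of those for which $t\in\R$, the quantity $2\operatorname{Re}w^l_j+t|w^l_j|^2$ is independent of $j$ for each $l$, and $\operatorname{Im}w^1_1=1+t\operatorname{Re}w^1_1$.
\end{itemize}
The parameters $t$ and $w^l$ can be read from the linear and translation parts of the $y(a_l)$. So in both cases $Y$ is defined near the inclusion by polynomials with algebraic coefficients.

Let $\mathfrak{a}\cong\R^r$ be the space of $\zeta\in\C^{r-1}$ whose entries have equal real parts. For $t\ne0$, the substitution $1+tw_j=e^{\zeta_j}$ identifies the similarities $\tau_t(w)$ with $\mathfrak{a}/2\pi i\Z^{r-1}$. This is a closed subgroup of $G$ that preserves a geodesic. Taking principal logarithms on the generators lifts $y$ to a homomorphism $\phi:P\to\mathfrak{a}$. We now choose points of $Y$ at which $\phi(P)$ contains $2\pi i\Z^{r-1}$.

Suppose $r=2$, and identify $P$ with $\Z[i]$. For $m=p+iq$ consider the equation
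$$\phi(m)=p\log(1+t)+q\log(1+it)=2\pi i.$$
On the disc $|mt|\le10$, its left side is $mt+O(1/|m|)$. By Rouch\'e's theorem, for large $|m|$ there is a unique solution in this disc, and it is a simple root. The corresponding point $y_m\in Y$ has kernel $N_m=\Z m$.

Suppose $r\ge3$. For large $n$ put $t=\tan(2\pi/n)$ and
$$\phi(a_0)=\log(1+t)\,\mathbf{1},\qquad \phi(a_l)=\frac{2\pi i\epsilon_l+\phi(a_{l-1})}{n}\quad(1\le l\le r-1).$$
Then $w^l\to i\epsilon_l$ as $n\to\infty$. The last equation of $Y$ says that the first entry of $\operatorname{Im}\phi(a_1)$ is $\arctan t$, and this holds. We obtain a point $y_n\in Y$ whose kernel $N_n$ is generated by the elements $na_l-a_{l-1}$. Thus $P/N_n\cong\Z$.

To treat the two cases together, when $r=2$ we let $y_n$ and $N_n$ run through an enumeration of the $y_m$ and $N_m$.

\begin{lem}\label{cusp lemma}
The $y_n$ converge strongly to the inclusion. For large $n$ the group $y_n(P)$ is convex cocompact, and no nonzero tangent vector to $Y$ at $y_n$ keeps $N_n$ in the kernel to first order.
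\end{lem}

\begin{proof}
The maps $\phi/t$ converge to the inclusion of $P$ in $\C^{r-1}$. So $|\phi(a)|\ge\kappa|t||a|$ for a fixed $\kappa>0$, and $\phi(P)$ is a lattice in $\mathfrak{a}$. This justifies the descriptions of the kernels above. It also shows that $y_n(P)=\phi(P)/2\pi i\Z^{r-1}$ is discrete and acts cocompactly on a geodesic.

Every element of $y_n(P)$ is $y_n(a)$ for some $a$ with all $|\operatorname{Im}\phi(a)_j|\le\pi$. If such elements stay in a compact subset of $G$, their translation parts $(e^{\phi(a)_j}-1)/t$ are bounded. Then $\phi(a)=O(|t|)$, so $a$ is bounded. This proves strong convergence.

A tangent vector that keeps $N_n$ in the kernel satisfies $\dot\phi=0$ on $N_n$. When $r=2$ it vanishes because the root is simple. When $r\ge3$ we get $n\dot\phi(a_l)=\dot\phi(a_{l-1})$. Since $\phi(a_0)$ is real, $\operatorname{Im}\dot\phi(a_1)=0$, and the last equation of $Y$ gives $\dot t=0$. Hence $\dot\phi(a_0)=0$, and then $\dot\phi=0$.
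\end{proof}

\subsection{The filled groups}
Apply the construction of Section \ref{deformation} to $K_0=P$ and $Y$. This gives the group $\Gamma=K*_F\Fh$ of Theorem \ref{main} or \ref{rank}, with $K=P*J$ for a free group $J$. Let $\sigma_n$ and $\rho_n$ be the representations of $K$ and $\Gamma$ corresponding to $y_n$, and put $K'=\sigma_n(K)$ and $\Lambda=\rho_n(\Gamma)$. From now on $n$ is large.

By Theorem \ref{strong}, $K'$ is convex cocompact. It is isomorphic to $(P/N_n)*J$, because a nontrivial free product has no nontrivial finite normal subgroup.

We claim that $W$ is $(K',F)$-embedded. Write $W=FW_0$ with $W_0\subset X(K)$ compact. The limit sets converge, so $W\subset X(K')$, and the nearest point projections of $W_0$ to the convex hulls of the $L(K')$ stay in a fixed compact subset of $\Hd$. Suppose that for infinitely many $n$ there is $g_n\in\sigma_n(K)\setminus F$ with $g_nW_0\cap W_0\ne\emptyset$. Then the $g_n$ are bounded. By strong convergence a subsequence tends to some $g\in K$. We have $gW_0\cap W_0\ne\emptyset$, so $g\in F$. Now $g^{-1}g_n\in\sigma_n(K)$ tends to the identity. Since the Chabauty limit is discrete and $G$ has no small subgroups, $g_n=g$ eventually. This contradiction proves the claim.

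Lemma \ref{combination} now shows that
$$\Lambda=K'*_F\Fh$$
is convex cocompact. So the kernel of $\rho_n$ is the normal closure of $N_n$, and $\Lambda$ is torsion-free when $P/N_n$ is. This proves part (1) of Theorem \ref{main} and its counterpart in Theorem \ref{rank}.

A cocycle on $\Lambda$ pulls back to a cocycle on $\Gamma$, at $\rho_n$, that vanishes on $N_n$. The isomorphism of Theorem \ref{universal} holds on a neighborhood of the inclusion. So this cocycle is the sum of a coboundary and a cocycle coming from a tangent vector to $Y$ at $y_n$. Coboundaries vanish on $N_n$, so the tangent vector is zero by Lemma \ref{cusp lemma}. This proves part (2).

An arithmetic group contains Schottky subgroups of every rank and virtually retracts onto them. Hence some cocompact lattice surjects onto the finitely generated group $\Gamma$, which proves part (5).

\subsection{Cusps that cannot be closed}
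Let a discrete group contain a parabolic subgroup of rank $r$. By Bieberbach's theorem it contains commuting elements $g_1,\dots,g_r$ that act as independent translations on an invariant Euclidean $r$-plane. On the corresponding subspace of $\R^{d+1}$ we have $g_j=\exp\xi_j$, where the $\xi_j$ are linearly independent and $\xi_j^3=0$. On this subspace $g_j-g_j^{-1}=2\xi_j$.

So for every representation $\rho$ near the inclusion, the matrices $\rho(g_j)-\rho(g_j)^{-1}$ are linearly independent commuting elements of $\g$. If no $\rho(g_j)$ is parabolic, these matrices are semisimple, and they lie in a Cartan subalgebra of $\mathfrak{so}(d+1,\C)$. Then $r\le(d+1)/2$. This proves the second half of Theorem \ref{rank}.

\section{Geometry of the ends}\label{ends}

It remains to prove parts (3) and (4) for $\Lambda=K'*_F\Fh$. The \emph{walls} of $\Lambda$, or of $\Fh$, are the translates under that group of the walls of the blocks $R_v$. They lie in the convex hull of the limit set. They fall into finitely many orbits and have cocompact stabilizers, so they are locally finite in $\Hd$.

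We recall from \cite[\S1]{Bo2} the structure of the limit set $L$ of a convex cocompact group that acts cocompactly on a tree with infinite convex cocompact edge and vertex groups. Let $L_v$ be the limit set of the stabilizer of $v$. For an oriented edge $e$, let $L_e$ be the closure of the union of the $L_v$ with $v$ ahead of $e$. Then $L_e\cup L_{\bar e}=L$, and $L_e\cap L_{\bar e}$ is the limit set of the edge group. As $e$ runs over the edges leaving $v$, the sets $L_e\setminus L_v$ partition $L\setminus L_v$ into relatively open subsets. Along any ray in the tree, the sets $L_e$ shrink to a point.

\begin{lem}\label{separation}
Two points in different components of $\Omega(\Fh)$ are separated by the boundary sphere of a wall of $\Fh$. The same holds for $\Lambda$.
\end{lem}

\begin{proof}
Suppose $x$ and $y$ violate the first statement, and use the tree of Proposition \ref{body}(b). For each vertex $v$ both points lie in the same open ball $O_v$ of $S\setminus L_v$. We use the Phragm\'en--Brouwer property \cite[Ch.~II]{Wi}: if a relatively closed subset of an open ball separates two points, then so does one of its components.

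Fix $v$. By this property there is an edge $e=vw$ such that $L_e$ separates $x$ from $y$ in $O_v$. So $L_v\cup L_e$ separates them in $S$, and hence in $O_w$. The set $L_v$ does not separate them in $O_w$, because $O_v\cap O_w$ is connected. By the same property, $L_{e'}$ separates them in $O_w$ for some edge $e'\ne\bar e$ leaving $w$. Thus $L_w\cup L_{e'}\subset L_e$ separates them in $S$. Continuing, we find a ray along which every $L_e$ separates $x$ from $y$. This is impossible, since these sets shrink to a limit point.

Now let $L(\Lambda)$ separate $x$ from $y$, and let $\Xi$ be a minimal closed subset that does so. Let $e$ be an edge of the tree of the amalgam $K'*_F\Fh$. The closed sets $\Xi\cap L_e$ and $\Xi\cap L_{\bar e}$ meet in a totally disconnected set $\Xi_0$, because $F$ is free. As $\dim S\ge3$, Alexander duality gives $H_1(S\setminus\Xi_0)=0$. By the Mayer--Vietoris sequence one of the two sets separates $x$ from $y$, and so equals $\Xi$.

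A totally disconnected set does not separate $S$, so each edge has exactly one orientation $e$ with $\Xi\subset L_e$. There is no infinite directed ray. So at some vertex $v$ all edges point inward, and $\Xi\subset L_v$. The limit set of the virtually free group $K'$ is totally disconnected. Hence $L_v$ is a translate of $L(\Fh)$, and the first statement applies.
\end{proof}

The walls cut $\Hd$ into closed convex \emph{chambers}. A component $\Omega_0$ of $\Omega(\Lambda)$ lies in the ideal boundary of a unique chamber $\mathcal{D}$. By Lemma \ref{separation}, different components give different chambers, so the stabilizer $B$ of $\Omega_0$ is the stabilizer of $\mathcal{D}$. The chambers are locally finite, and $\Lambda$ acts cocompactly on the convex hull of its limit set. So $B$ acts cocompactly on the intersection of $\mathcal{D}$ with this hull, which is a nonempty convex set. Therefore \emph{every boundary subgroup is convex cocompact}.

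We now deform $B$. By Lemma \ref{combination}(c), $\Omega(\Lambda)$ is covered by the translates of the tiles $T_{K'}$ and $T_{\Fh}$.

\subsection*{The outer end}
The set $T_{K'}\cap S$ is nonempty, since it contains $V\cap W\cap S$. The proof of Lemma \ref{combination} shows that each coset of $\Fh$ has a representative $\gamma$ with $T_{K'}\subset\gamma V$. The set $\gamma V\cap S$ is connected and misses $\gamma L(\Fh)$. So no wall separates two points of $T_{K'}\cap S$, and by Lemma \ref{separation} this set lies in a single component $\Omega_0$.

The stabilizer $B$ of this component contains the Zariski dense group $K'$. So $\Omega_0$ is not a round ball, and the part of the convex core boundary facing it is not totally geodesic. This proves part (3).

Let $e=vw$ be an edge of $\mathcal{T}$ on the lift of the petal of $f_0$ that starts at the base vertex. We have $K'=\sigma_n(K_1)*\langle f_0\rangle$ and $F=F_1*\langle f_0\rangle$. Together with Proposition \ref{body}(b), this shows that $\Lambda$ is an HNN extension over $E_e$ with stable letter $f_0$, whose base group contains $F_1$.

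Consider the action of $B$ on the tree of this extension. The endpoints of the edge fixed by $E_e$ have stabilizers in $B$ containing $F_1$ and $f_0F_1f_0^{-1}$, so these stabilizers have trivial centralizers. Since $\Omega_0$ meets $V$, it lies in the components $S\setminus D_v$ of $\Omega(R_v)$ and $S\setminus D_w$ of $\Omega(R_w)$. So $B\cap E_e$ preserves both $D_v$ and $D_w$, and it commutes with the rotations about $\partial D_v\cap\partial D_w$. Bending, as in Section \ref{deformations}, gives a nontrivial deformation of $B$.

\subsection*{The inner ends}
Suppose $\Omega_0$ meets no translate of $T_{K'}$. After a translation it lies in $T_{\Fh}$. It is then a component of $\Omega(\Fh)$, and $B<\Fh$ by Lemma \ref{combination}(b). We now work only with the walls of $\Fh$ and its Bass--Serre tree. Write $R_v$ for the stabilizer of any vertex of this tree, and $C_v$ for the convex hull of $L_v$.

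By Lemma \ref{separation}, $B$ is the stabilizer in $\Fh$ of a chamber $\mathcal{D}$. Choose a face of $\mathcal{D}$, lying in a wall $H$ of a block $R_v$. By Proposition \ref{body}(b), any wall crossing $H$ belongs to a block adjacent to $R_v$, and any two such walls are disjoint.

First suppose that some wall crosses $H$. Then our face meets a second face of $\mathcal{D}$, lying in a wall $H'$ of an adjacent block $R_w$. The stabilizer in $R_v$ of the first face preserves $\mathcal{D}$ and acts cocompactly on that face. The face is bounded by disjoint hyperplanes of $H$, so its ideal boundary spans the same linear subspace as $H$. Hence $B\cap R_v$ has trivial centralizer, and likewise $B\cap R_w$. The group $B\cap R_v\cap R_w$ preserves the balls beyond $H$ and $H'$, since these contain $\Omega_0$. It therefore commutes with the rotations about $H\cap H'$, and bending along the edge $vw$ deforms $B$ nontrivially.

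Finally suppose that no wall crosses $H$, so that the face is all of $H$. Let $O\supset\Omega_0$ be the open ball beyond $H$. We claim that no $L_u$ meets $O$. Otherwise choose such a vertex $u$ as close as possible to $v$. If $u$ is not adjacent to $v$, the connected set $L_u$ misses $\partial O$ and so lies in $O$. Then the limit set of the preceding vertex also meets $O$, contrary to the choice of $u$. If $u$ is adjacent to $v$, then $C_u$ meets both $C_v$ and the open half-space beyond $H$. So it meets $H$, and it contains $H$ because none of its walls crosses $H$. By convexity $C_u$ contains interior points of $\mathcal{D}$, and hence all of $\mathcal{D}$. This would put $\Omega_0$ inside $L_u$, which proves the claim.

The union of the $L_u$ is dense in $L(\Fh)$, so $\Omega_0=O$. The blocks having $H$ as a wall are pairwise adjacent, and $B$ permutes them without inversions, so $B$ fixes $v$. Thus $B$ is the stabilizer of $H$ in $R_v$, and it has nontrivial deformations by Lemma \ref{block lemma}(b).

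This proves part (4), and completes the proofs of Theorems \ref{main} and \ref{rank}. \qed

\section{Fuchsian ends}\label{fuchsian section}

As observed in \cite{KS2}, doubling rules out deformations that keep the boundary totally geodesic. At the infinitesimal level, a change of sign makes the same idea rule out the deformations that bend the boundary.

We use the following theorem of Weil \cite{We1} and Garland and Raghunathan \cite{GR}. A complete finite volume hyperbolic manifold of dimension at least $4$ has vanishing first cohomology with coefficients in its flat bundle of germs of Killing fields.

\begin{proof}[Proof of Theorem \ref{fuchsian}]
Let $M$ be the manifold, let $DM=M\cup M'$ be its double, and let $\iota$ be the reflection exchanging the two halves. Let $\E$ be the flat bundle of germs of Killing fields on $DM$. We must show that $H^1(M;\E)=0$.

The manifold $DM$ is complete and has finite volume, so $H^1(DM;\E)=0$. The fixed set $\partial M$ of $\iota$ meets each cusp of $DM$ in finitely many cusps. It is therefore a finite union of complete finite volume hyperbolic manifolds of dimension $d-1\ge4$.

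Along $\partial M$, the action of $\iota$ splits $\E$ into flat eigenbundles $\E_+\oplus\E_-$. The summand $\E_+$ is the bundle of germs of Killing fields of $\partial M$, so $H^1(\partial M;\E_+)=0$. Hence $\iota^*$ acts as $-1$ on $H^1(\partial M;\E)$.

Let $c\in H^1(M;\E)$. Then $c$ and $-\iota^*c\in H^1(M';\E)$ have the same restriction to $\partial M$. By the Mayer--Vietoris sequence they are restrictions of a class in $H^1(DM;\E)=0$. So $c=0$.
\end{proof}

\end{document}
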